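\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\kmin}{\kappa_{\min}}
\newcommand{\kmax}{\kappa_{\max}}

\title{On the ergodicity of frame flows below quarter pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brin conjectured that the frame flow of a closed negatively curved $n$-manifold is ergodic whenever the holonomy group is $\SO(n)$. We prove this for $n\neq 7,8$ when the curvature is pointwise $\delta$-pinched with $\delta>2/11$. In dimension seven we show that $2/9$-pinching implies ergodicity.
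\end{abstract}

\section{Introduction}

Let $M$ be a smooth, closed, connected, oriented Riemannian manifold of dimension $n\geq 3$ with negative sectional curvature. The \emph{frame flow} moves an oriented orthonormal frame by parallel transport along the geodesic determined by its first vector. It preserves a smooth measure and covers the geodesic flow on the unit sphere bundle $SM$.

The geodesic flow is always ergodic, but the frame flow need not be. If the holonomy group is not $\SO(n)$, then by Berger's classification its identity component is $\mathrm{U}(n/2)$, $\mathrm{Sp}(n/4)\mathrm{Sp}(1)$ or $\mathrm{Spin}(9)$. The corresponding parallel tensors give non-constant first integrals. M. Brin \cite[Conjecture 2.9]{Brin} predicted that there is no other obstruction.

\medskip
\noindent{\bf Question.} If the holonomy group is $\SO(n)$, is the frame flow ergodic?
\medskip

We write $\kappa>0$ for \emph{minus} the sectional curvature, and $\kmin(x)$, $\kmax(x)$ for its extreme values at $x$. We call $M$ \emph{$\delta$-pinched} if $\kmin(x)\geq\delta\,\kmax(x)$ for every $x$. This is weaker than the usual global condition.

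For odd $n\neq7$, Brin and M. Gromov \cite{BG} proved ergodicity by a topological argument. The other dimensions were treated for pinching constants near $1$ in \cite{BK,BP}. M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann \cite{CLMS} brought in the Pestov identity and obtained thresholds between $0.27$ and $0.63$, depending on $n$. Recently H. Zhang and S. Zhang \cite{ZZ} proved ergodicity under strict $1/4$-pinching, which was a separate conjecture of Brin \cite[Conjecture 2.6]{Brin}.

In all these results the hypotheses already force the holonomy to be $\SO(n)$. At $\delta=1/4$ non-ergodic examples appear, and from there on one has to show that first integrals are parallel, since they need not be trivial. We do this in an explicit range.

\begin{thmA}
Let $n\neq7,8$ and let $M$ be $\delta$-pinched with $\delta>2/11$. Then the frame flow is ergodic if and only if the holonomy group is $\SO(n)$.
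\end{thmA}

For instance, closed complex hyperbolic manifolds of dimension $n\geq4$ carry no strictly $1/4$-pinched metric \cite{Her,YZ}. If $n\neq8$, Theorem A shows that among the metrics $C^2$-close to the symmetric one, ergodicity fails exactly for those which are locally K\"ahler.

In dimension seven the holonomy is always $\SO(7)$, and ergodicity is expected without any pinching \cite{CLMS}. Here too we can pass below $1/4$.

\begin{thmB}
If $n=7$ and $M$ is $2/9$-pinched, then the frame flow is ergodic.
\end{thmB}

Our argument has some resemblance to the work of D. Jane and G.P. Paternain \cite{JP} on thermostats on surfaces, which builds on \cite{SU}. The task there is to show that a solution of a transport equation has low degree in the velocities. The standard Pestov identity does this only under a smallness assumption. They remove the assumption by modifying both the derivatives and the function to which the identity is applied, until the remainder is a curvature term with a sign. We work on the bundle of orthonormal pairs, where the surface identity survives up to an extra vertical term. For Theorem A we remove this term by evaluating at a maximum, after modifying the unknown. For Theorem B we integrate, and complete squares with two modified derivatives.

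The identity alone would stop at $1/4$, so Theorem A has two further ingredients. The theory of quadratic forms shows that an invariant projector of small rank has degree $2$ modulo $4$ (Section \ref{SECsquares}). This excludes the degree which the identity first allows at $\delta=1/4$. We then show that invariant projectors of degree $2$ are parallel as soon as $\delta>5/32$ (Section \ref{SECquadratic}).

We do not answer the Question for arbitrary pinching. In dimension eight our proof gives the conclusion of Theorem A only when the group $G$ of Theorem \ref{THMknown} is reducible. The remaining case suggests the following.

\medskip
\noindent{\bf Question.} Let $M$ be a negatively curved $8$-manifold with holonomy $\SO(8)$. Can the spaces $v^\perp$ carry a $G_2$-structure which is parallel along all geodesics?

\section{A differential identity}\label{SECidentity}

Let $N\to SM$ be the bundle with fibre $v^\perp$ at $v$, and let $X$ denote covariant differentiation along the geodesic flow. A smooth section $f$ is \emph{invariant} if $Xf=0$. Since the geodesic flow is transitive, invariant functions are constant.

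A section over $SM$ of a bundle pulled back from $M$ has \emph{degree} $k$ if on each sphere it is the restriction of a polynomial of degree at most $k$, with $k$ minimal. Its \emph{leading part} is the homogeneous part of degree $k$, restricted to the cone of null vectors $z\in T_xM\otimes\CC$. This is well defined and not identically zero. The cone is irreducible, so degrees of scalar polynomials add under multiplication.

We start from the following known results. Part (i) is Brin's theory of the transitivity group, in the form given in \cite[Section 3]{CLMS}. Part (ii) is also found there, and rests on \cite{Leo,CC}; see \cite{BHJM} for $n\equiv2\bmod 4$. Part (iii) is \cite[Theorem 4.1]{GPSU}.

\begin{theorem}\label{THMknown}
Suppose the frame flow is not ergodic. After passing to a finite cover of $M$, there is a proper closed connected subgroup $G\subset\SO(n-1)$ with the following properties.
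\begin{enumerate}
\item[(i)] The structure group of $N$ reduces to $G$, and invariant tensors on $N$ correspond to $G$-fixed tensors on $\RR^{n-1}$.
\item[(ii)] If $n$ is odd, then $n=7$ and $G\subset\mathrm{U}(3)$. If $n\neq8$ is even, then either $G$ is reducible, or $n=134$ and $G$ is the adjoint group of $E_7$ acting on its Lie algebra.
\item[(iii)] Every invariant tensor has finite degree.
\end{enumerate}
\end{theorem}

We put $R(a,b)=\nabla^2_{a,b}-\nabla^2_{b,a}$ and $R(a,b,c,d)=\ip{R(a,b)c}{d}$. Thus $R(a,b,a,b)=\kappa(a,b)$ for orthonormal $a,b$. Berger's inequality \cite{Ber} states that
\begin{equation}\label{EQNberger}
|R(a,b,c,d)|\leq\tfrac23(\kmax-\kmin)\qquad\text{for orthonormal }a,b,c,d.
\end{equation}

Let $S_2M$ be the bundle of orthonormal pairs $(e_1,e_2)$. Write $\sigma$ for the plane of the pair and $z=e_1+ie_2$. The horizontal lifts $X$ and $H$ of $e_1$ and $e_2$ are volume preserving vector fields on $S_2M$.

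Let $\mathcal{E}$ be a Hermitian bundle with a unitary connection. Let $u$ be a smooth field of $\mathcal{E}$-valued homogeneous polynomials of degree $k$ such that
\begin{equation}\label{EQNnull}
(\nabla_zu)(z)=0\qquad\text{for all null }z.
\end{equation}
The leading part of an invariant section satisfies (\ref{EQNnull}). Curvature acts on $u$ by $(R\cdot u)(z)=R^{\mathcal E}u(z)-du_z(Rz)$.

\begin{lemma}[Pestov identity on pairs]\label{THMpestov}
The function $h=|u(z)|^2$ on $S_2M$ satisfies
\begin{equation}\label{EQNpestov}
\tfrac12(X^2+H^2)h=|Xu|^2+|Hu|^2+\mathcal{R}(u),
\end{equation}
where $\mathcal{R}(u)=\mathrm{Re}\,\ip{-i(R(e_1,e_2)\cdot u)(z)}{u(z)}$. At a maximum of $h$,
\begin{equation}\label{EQNmax}
k\,\kappa(\sigma)\,|u|^2\leq\ip{iR^{\mathcal E}(e_1,e_2)u}{u}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating (\ref{EQNnull}) gives $(\nabla^2_{\bar z,z}u)(z)=0$. This says that $(X^2+H^2)u=-i(R(e_1,e_2)\cdot u)(z)$, and (\ref{EQNpestov}) follows.

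We have $R(e_1,e_2)z=-i\kappa z+\zeta$ with $\zeta\in\sigma^\perp\otimes\CC$. Both $\zeta$ and $i\zeta$ are tangent to the fibre of $S_2M$, so $\ip{du_z(\zeta)}{u}=0$ at a maximum. Since $du_z(z)=ku$, at such a point
\[
\mathcal{R}(u)=k\kappa|u|^2-\ip{iR^{\mathcal E}(e_1,e_2)u}{u}.
\]
By (\ref{EQNpestov}) this is non-positive.
\end{proof}

For tensors on $N$, the right hand side of (\ref{EQNmax}) contains components of $R$ which mix $\sigma$ and $\sigma^\perp$. They disappear once we modify $u$.

\begin{proposition}\label{THMdegree}
If $M$ is $\delta$-pinched, an invariant section of $N\otimes N$ has degree at most $\max\{2,\,4(1-\delta)/(3\delta)\}$.
\end{proposition}

\begin{proof}
Let $k$ be the degree and $u$ the leading part. Both factors of $u(z)$ lie in the annihilator $\CC z\oplus(\sigma^\perp\otimes\CC)$ of $z$. Apply $z\wedge\cdot$ to as many of the two factors as possible without making the result vanish identically. Say this number is $j\in\{0,1,2\}$. The new field has degree $k+j$ and satisfies (\ref{EQNnull}). Its modified factors lie in $z\wedge(\sigma^\perp\otimes\CC)$. By the choice of $j$, the others lie in $\CC z$.

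The Hermitian form of $iR(e_1,e_2)$ equals $\kappa$ on $\CC z$. On $z\wedge(\sigma^\perp\otimes\CC)$ it is $\kappa$ plus the form of $iR(e_1,e_2)$ on $\sigma^\perp\otimes\CC$. By (\ref{EQNberger}) the latter is at most $\Lambda\kappa$, where $\Lambda=2(1-\delta)/(3\delta)$. So (\ref{EQNmax}) gives $k+j\leq2+j\Lambda$, and hence $k\leq\max\{2,2\Lambda\}$.
\end{proof}

\section{Projectors and sums of squares}\label{SECsquares}

This section concerns a single sphere. The use of sums of squares to restrict polynomial maps on spheres goes back to R. Wood \cite{Wood}.

Let $L=\RR(t_2,\dots,t_n)$ be the function field of $\PP^{n-1}$ over $\RR$, and put $q=1+t_2^2+\dots+t_n^2$. Let $Q\subset\PP^{n-1}$ be the quadric $q=0$, with function field $\RR(Q)$. We write $W$ for the Witt group, and call a class \emph{unramified} on a smooth variety if its second residue along every prime divisor vanishes. We need four facts, of which the first three are in \cite{Lam}.
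\begin{enumerate}
\item[(a)] (Cassels) $q$ is not a sum of $n-1$ squares in $L$.
\item[(b)] (Pfister) The level $s$ of $\RR(Q)$ is the largest power of $2$ less than $n$. So $s\geq n/2$, the form $s\langle1\rangle$ is anisotropic over $\RR(Q)$, and $2s\langle1\rangle$ is hyperbolic.
\item[(c)] (Milnor) A class in $W(L)$ which is unramified on $\PP^{n-1}$ comes from $W(\RR)$.
\item[(d)] (Kahn and Sujatha) A class in $W(\RR(Q))$ which is unramified on $Q$ comes from $W(\RR)$.
\end{enumerate}
For (d), it is proved in \cite{KS} that in characteristic zero the unramified Witt ring of a Pfister quadric comes from the ground field. This ring is a stable birational invariant. As $n\langle1\rangle$ is a neighbour of the Pfister form $2s\langle1\rangle$, the two quadrics are stably birational.

\begin{proposition}\label{THMparity}
Let $\pi(v)$, $v\in S^{n-1}$, be an even polynomial family of orthogonal projectors of $\RR^n$ with $\pi(v)v=0$. If their rank $r$ satisfies $0<r<n/2$, then the degree of $\pi$ is $2$ modulo $4$.
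\end{proposition}

\begin{proof}
Let $k$ be the degree. Extended homogeneously of degree zero, $\pi$ is a symmetric idempotent matrix over $L$. It is regular off $Q$ and has a pole of order exactly $k/2$ along $Q$. Its image $E$ is therefore a quadratic space over $L$ which is unramified off $Q$.

Take the second residue of $E$ along $Q$, with uniformiser $q$. In another affine chart the uniformiser changes by a square, so the residue does not depend on the chart. It is unramified on $Q$, because consecutive maps in the Gersten--Witt complex compose to zero \cite{BW}. By (d) and (b) it equals $a\langle1\rangle$ with $|a|\leq s$. By (c),
\[
[E]=a\langle q\rangle+b\langle1\rangle\quad\text{in }W(L)
\]
for some integer $b$. Taking the signature at a real point gives $a+b=r$.

Diagonalise $E$, with $r_1$ entries of odd and $r_0$ entries of even valuation along $Q$. The second residue gives $|a|\leq r_1$, so $0\leq b\leq2r<2s$. The first residue gives $\min\{b,2s-b\}\leq r_0$. If $2s-b\leq r_0$, then $2s\leq r+|a|+r_0\leq2r$, which is false. Hence $b\leq r_0$, and this forces $a=r_1$ and $b=r_0$. Thus $E$ is isometric to $a\langle q\rangle\perp b\langle1\rangle$.

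The vector $(1,t_2,\dots,t_n)$ has square length $q$ and is orthogonal to $E$. If $b>0$, Witt cancellation shows that $(n-1)\langle1\rangle$ represents $q$, contrary to (a). So $E\cong r\langle q\rangle$, and $\pi=q^{-1}YY^T$ for an $n\times r$ matrix $Y$ over $L$.

Write $Y=q^{-e}Y_0$, with $Y_0$ regular and non-zero at the generic point of $Q$. The diagonal entries of $Y_0Y_0^T$ are sums of $r$ squares. By (b) they do not all vanish on $Q$. Therefore $k/2=1+2e$.
\end{proof}

\section{Quadratic projectors}\label{SECquadratic}

Throughout this section $\pi$ is an even invariant orthogonal projector of $N$ of degree two. We extend it to a quadratic form in $v$, with polarisation $\pi(a,b)$. Then
\[
\pi(v)v=0,\qquad\pi(v)^2=|v|^2\pi(v),\qquad(\nabla_v\pi)(v)=0.
\]
For a unit vector $v$ write $v^\perp=E_v\oplus F_v$, where $E_v$ is the image of $\pi(v)$ and the sum is orthogonal. The projector onto $F_v$ has all the same properties.

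Polarising the first equation gives
\begin{equation}\label{EQNcyclic}
\pi(a,b)c+\pi(b,c)a+\pi(c,a)b=0.
\end{equation}
Hence $A(a,b):=\ip{\pi(a)b}{b}=-2\ip{\pi(a,b)a}{b}$ is symmetric in $a$ and $b$. On orthonormal pairs it depends only on their plane, and takes values in $[0,1]$. It equals $1$ exactly when $b\in E_a$, and $0$ exactly when $b\in F_a$. In particular both of these relations are symmetric.

Now let $v$ be a unit vector and $a,b\perp v$. Polarising the second equation shows that $\pi(v,a)$ maps $E_v$ into $\ker\pi(v)$ and $\ker\pi(v)$ into $E_v$. With braces denoting anticommutators, it also gives
\begin{equation}\label{EQNsecond}
\{\pi(v),\pi(a,b)\}+2\{\pi(v,a),\pi(v,b)\}=\pi(a,b)+\ip{a}{b}\pi(v).
\end{equation}
For a unit vector $y\in E_v$ it follows that
\begin{equation}\label{EQNnorm}
|2\pi(v,a)y|^2=|a|^2-A(a,y).
\end{equation}

Curvature enters through the next lemma. Its proof contains an inequality analogous to A. Gray's identity for nearly K\"ahler manifolds \cite{Gray}.

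\begin{lemma}\label{THMfour}
Let $v,y$ be orthonormal with $y\in E_v$. Then $K_{vy}:=2\pi(v,\cdot)y$ is an orthogonal complex structure on $D=F_v\cap F_y$, and $K_{yv}=-K_{vy}$. For each unit $w\in D$ we have $K_{vy}w\in E_w$, and there is a plane $\sigma$ with $A(\sigma)=0$ and
\[
\kappa(v,y)+\kappa(w,K_{vy}w)\geq8\kappa(\sigma).
\]
\end{lemma}

\begin{proof}
Let $w\in D$ be a unit vector. Since $\pi(w)$ kills the plane $\tau$ of $v$ and $y$, we have $\pi(v')w=0$ for all $v'\in\tau$. By (\ref{EQNcyclic}),
\[
\pi(v,w)v=\pi(y,w)y=0,\qquad\pi(y,w)v=-\pi(v,w)y.
\]
So $K_{vy}$ depends only on the oriented plane $\tau$, and $K_{yv}=-K_{vy}$.

By (\ref{EQNnorm}), $c=K_{vy}w$ is a unit vector. It lies in $\ker\pi(v)$, and by symmetry in $\ker\pi(y)$. These two kernels meet in $D$. For $v_\theta=v\cos\theta+w\sin\theta$ we find
\[
\pi(v_\theta)y=\cos\theta\,(y\cos\theta+c\sin\theta).
\]
As $\pi(v_\theta)$ is a projector depending continuously on $\theta$, for every $\theta$
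\begin{equation}\label{EQNrotate}
y\cos\theta+c\sin\theta\in E_{v_\theta},\qquad -y\sin\theta+c\cos\theta\in\ker\pi(v_\theta).
\end{equation}
In particular $c\in E_w$, so $c\perp w$. Thus $K_{vy}$ is a skew isometry of $D$.

On the span of $v,y,w,c$ define a complex structure by $Iv=y$ and $Iw=c$. After rotating the pairs $(v,y)$ and $(w,c)$, any unit vector in this span has the form $v_\theta$. So (\ref{EQNrotate}) and $A(v,w)=0$ show that $A$ vanishes on every Lagrangian plane.

Transport the four vectors along the geodesic with velocity $v$, and consider $g(t)=\ip{2\pi(v,w)y}{c}$. The operator $2\pi(v,w)$ is the difference of the projectors $\pi((v\pm w)/\sqrt2)$, so its norm is at most $1$. Hence $g\leq1=g(0)$. For the same reason the functional $a\mapsto\ip{2\pi(v,a)y}{c}$ on $v^\perp$ has norm at most $1$. At $t=0$ it must therefore be $\ip{a}{w}$.

Polarising and differentiating $(\nabla_v\pi)(v)=0$ gives
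\[
2(\nabla^2_{v,v}\pi)(v,w)=-(\nabla^2_{v,w}\pi)(v)=-[R(v,w),\pi(v)]+2\pi(v,R(v,w)v).
\]
Thus $g''(0)\leq0$ reads $\kappa(v,w)\leq R(v,w,Iv,Iw)$. The same holds with $v$ replaced by $y$, with $w$ replaced by $c$, and with both.

Regard $R$ as a quadratic form on bivectors. Let $p_1,p_2,p_3$ be the unit self-dual bivectors proportional to
\[
v\wedge y+w\wedge c,\qquad v\wedge w-y\wedge c,\qquad v\wedge c+y\wedge w.
\]
The four inequalities add up to $R(p_2)+R(p_3)\leq0$. The Lagrangian planes are the bivectors $(p+p^-)/\sqrt2$, where $p$ is a unit vector in the span of $p_2,p_3$ and $p^-$ is unit and anti-self-dual. Let $\sigma$ minimise $\kappa$ among them. Averaging over $p=\pm p_2,\pm p_3$ gives $R(p^-)\geq2\kappa(\sigma)$ for every $p^-$.

By the Bianchi identity, $R$ has the same trace on self-dual and anti-self-dual bivectors. So $R(p_1)\geq6\kappa(\sigma)$. Finally, $\kappa(v,y)+\kappa(w,c)=R(p_1)+R(p^-)$ for $p^-=(v\wedge y-w\wedge c)/\sqrt2$.
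\end{proof}

The following dichotomy is purely algebraic.

\begin{lemma}\label{THMdichotomy}
Suppose $\pi$ has rank at least two, and fix a point of $M$. Let $\mu$ be the minimum of $A(y,w)$ over orthonormal triples $v,y,w$ with $y,w\in E_v$. Then $\mu=0$ or $\mu=1$.
\end{lemma}

\begin{proof}
Suppose $0<\mu<1$ and take a minimising triple. Varying $y$ and $w$ within $E_v$ shows that
\[
\pi(w)y=\mu y+f,\qquad\pi(y)w=\mu w+f',\qquad f,f'\in F_v.
\]
Here $|f|^2=\mu-\mu^2>0$. We have $\pi(y')v=v$ for all unit $y'\in E_v$, so $\pi(y,w)v=0$. By (\ref{EQNcyclic}) we may put $c=\pi(v,w)y=-\pi(v,y)w$.

Move $v$ in a direction $a\in F_v$, and move $y,w$ by parallel transport in the bundle $E$. Their velocities are $2\pi(v,a)y$ and $2\pi(v,a)w$, which lie in $F_v$. Minimality gives $g_1+g_2=0$, where
\[
g_1=\ip{\pi(w)y}{\pi(v,a)y},\qquad g_2=\ip{\pi(y)w}{\pi(v,a)w}.
\]
We claim that $g_1=g_2$. Use (\ref{EQNsecond}) at the unit vector $w$ with the pair $(v,a)$, and evaluate the quadratic form at $y$. This gives $g_1=-2\ip{c}{\pi(w,a)y}$. Similarly $g_2=2\ip{c}{\pi(y,a)w}$. By (\ref{EQNcyclic}),
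\[
g_1-g_2=2\ip{\pi(y,w)c}{a}.
\]
Next use (\ref{EQNsecond}) at $w$ with the pair $(v,y)$, and apply it to $y$. Since $2\pi(v,y)y=-v$, $\pi(w)v=v$ and $2\pi(w,y)y=-\pi(y)w$, we obtain
\[
2\pi(y,w)c=\pi(v,w)\pi(y)w-\pi(v,y)\pi(w)y=\pi(v,w)f'-\pi(v,y)f.
\]
The right hand side lies in $E_v$, which proves the claim.

Hence $\ip{f}{\pi(v,a)y}=g_1=0$ for all $a\in F_v$. The endomorphism $\pi(v,\cdot)y$ of $F_v$ is skew, because $2\ip{\pi(v,a)y}{a}=-\ip{y}{\pi(a)v}=0$. So $\pi(v,f)y=0$, and $f\in E_y$ by (\ref{EQNnorm}). Now $v$ and $f$ are orthogonal vectors of $E_y$ with $A(v,f)=0$. This contradicts $\mu>0$.
\end{proof}

\begin{proposition}\label{THMparallel}
Suppose $\pi$ has rank $r$ with $0<r<n/2$, and $M$ is $\delta$-pinched with $\delta>5/32$. Then $\nabla\pi=0$.
\end{proposition}

\begin{proof}
Let $r=1$. By unique factorisation $\pi(v)=p(v)\,\xi(v)\otimes\xi(v)$, with $p$ and $\xi$ polynomial. The vector $\xi$ is not constant since $\pi(v)v=0$. Thus $\pi(v)=Jv\otimes Jv$ for an orthogonal complex structure $J$, defined up to sign. On a cover of degree at most two, $J$ is smooth and $(\nabla_vJ)v=0$. A Killing $2$-form on a closed negatively curved manifold is parallel \cite[Proposition 4.2]{BMS}, so we are done.

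Now let $r\geq2$, and suppose $\mu=0$ at some point. There are then orthonormal $y,w$ with $w\in F_y$ and $E_y\cap E_w\neq0$. Lemma \ref{THMfour} for the projector onto $F$ gives a plane $\tau$ with $A(\tau)=1$ and $8\kappa(\tau)\leq2\kmax$. Apply the lemma again, this time to $\pi$ and $\tau$. The space $D$ has dimension at least $n-2r>0$, so
\[
8\kmin\leq\kappa(\tau)+\kmax\leq\tfrac54\kmax.
\]
This contradicts $\delta>5/32$.

By Lemma \ref{THMdichotomy}, $\mu=1$ everywhere. Put $P_v=\RR v\oplus E_v$. Then $P_y=P_v$ for every unit $y\in E_v$. Any unit vector $v'\in P_v$ is orthogonal to such a $y$, so $P_{v'}=P_v$ as well.

Fix one of these spaces $P$, and let $F=P^\perp$. For orthonormal $v,y\in P$ put $\varphi_{vy}(a)=(\nabla_a\pi)(v)y$. The symmetric operator $(\nabla_a\pi)(v)$ kills $v$, maps $E_v$ into $F$, and maps $F$ into $E_v$. So it suffices to show that $\varphi_{vy}=0$.

We know that $\varphi_{vy}(v)=0$. By the symmetry of $A$,
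\[
\ip{(\nabla_a\pi)(v)a}{a}=\ip{(\nabla_a\pi)(a)v}{v}=0.
\]
Polarising in $a$ shows that $\varphi_{vy}(y)=0$, and that $\varphi_{vy}|_F$ is skew.

Transport $v$ and $y$ along a curve with initial velocity $a$. The vector $\pi(v)y$ has initial covariant derivative $\varphi_{vy}(a)$, and it always determines the same space $P$ as $v$. Differentiate the equality of the two projectors onto this space. Applying the result to $v$, and to a unit vector $y'\in P$ orthogonal to $v$ and $y$, gives
\begin{equation}\label{EQNcocycle}
\varphi_{yv}+K_{yv}\varphi_{vy}=0,\qquad\varphi_{yy'}+K_{yy'}\varphi_{vy}=\varphi_{vy'}.
\end{equation}
The second equation at $a=y'$ gives $\varphi_{vy}(y')=0$. Thus $\varphi_{vy}$ vanishes on $P$. On $F$, (\ref{EQNcocycle}) shows that $K_{yv'}\varphi_{vy}$ is skew for every $v'\in E_y$. Hence $\varphi_{vy}|_F$ anticommutes with all the $K_{yv'}$.

Let $K_1,\dots,K_r$ be these operators for an orthonormal basis of $E_y$. They are anticommuting complex structures. For a unit vector $w\in F$, the vectors $w,K_1w,\dots,K_rw$ span $P_w$ by Lemma \ref{THMfour}. The same is true for every unit vector in $P_w$. So $P_w$ is an irreducible Clifford module of dimension $r+1$, which forces $r=3$ or $r=7$.

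The product $K_1\cdots K_r$ is then a central involution, and acts as $\pm1$ on each $P_w$. Every vector of $F$ is an eigenvector, so the product is $\pm1$ on $F$. As $r$ is odd it anticommutes with $\varphi_{vy}|_F$, which must therefore vanish.
\end{proof}

\begin{thmA}
Let $n\neq7,8$ and let $M$ be $\delta$-pinched with $\delta>2/11$. Then the frame flow is ergodic if and only if the holonomy group is $\SO(n)$.
\end{thmA}

\begin{proof}
One direction was explained in the introduction. Suppose the flow is not ergodic, and pass to the cover in Theorem \ref{THMknown}. This does not change the identity component of the holonomy group. The dimension is even, and Lemma \ref{THMe7} in the Appendix excludes $E_7$. So $G$ is reducible, and $N$ has an invariant symmetric endomorphism which is not scalar.

Its even and odd parts are invariant, and so have constant eigenvalues. The spectrum of the odd part is symmetric about zero, and contains zero because $N$ has odd rank. Hence either the even part or the square of the odd part is even and not scalar. One of its spectral projectors $\pi$ has rank $r$ with $0<r<n/2$.

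By Proposition \ref{THMdegree} the degree of $\pi$ is less than $6$. By Proposition \ref{THMparity} it equals $2$. Since $2/11>5/32$, Proposition \ref{THMparallel} shows that $\pi$ is parallel. The holonomy group therefore preserves the function $A$ on planes. This function takes both the values $0$ and $1$, so the group is not $\SO(n)$.
\end{proof}

\begin{remark}
The degree bound is attained at $\delta=1/4$ by no projector of rank less than $n/2$, since it would give degree $4$. The constant $2/11$ is the value at which it first allows degree $6$.
\end{remark}

\section{Seven-manifolds in negative curvature}\label{SECseven}

Let $n=7$. Locally $M$ has a real spinor bundle $\Sigma$ of rank $8$, with $v\cdot v\cdot=-|v|^2$. Our spinors are defined up to sign and we only integrate quadratic expressions in them, so no spin structure is needed.

We sum over repeated indices in an orthonormal basis. Put $\kappa_{ab}(v)=R(v,e_a,v,e_b)$, and let $\mathbb{E}$ denote the mean over a standard Gaussian vector $v\in T_xM$. For a $\Sigma$-valued homogeneous harmonic polynomial $u$, define
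\[
\mathcal{P}(u)=\mathbb{E}\big[\kappa_{ab}\ip{\partial_au}{\partial_bu}-\ip{R^\Sigma(v,e_a)u}{\partial_au}\big].
\]
When $u$ has positive degree, the integral of $\mathcal{R}(u)$ over the fibre of $S_2M$ is a positive multiple of $\mathcal{P}(u)$. The factor depends only on the degree. This is checked in Subsection \ref{SECaverages}.

\begin{lemma}\label{THMpositive}
Let $u=v\cdot s(v)$, where $s\neq0$ is either a constant spinor, or $s(v)=v_as_a$ with $e_a\cdot s_a=0$. Then $u$ is harmonic, and $\mathcal{P}(u)>0$ if $\kmin\geq\frac29\kmax$.
\end{lemma}

\begin{proof}
We have $\Delta u=2e_a\cdot\partial_as=0$. Put $\Ric_{ab}=R_{cacb}$, which is positive definite in our convention, and $\rho_0=\Ric_{aa}$. The averages used below are computed in Subsection \ref{SECaverages}. For constant $s$ they give $\mathcal{P}(u)=\frac12\rho_0|s|^2$.

In the linear case normalise $\sum|s_a|^2=1$, and put
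\[
\rho_1=\Ric_{ab}\ip{s_a}{s_b},\qquad\rho_2=-\ip{R^\Sigma(e_a,e_b)s_a}{s_b}.
\]
Then $2\mathcal{P}(u)=\rho_0+22\rho_1+30\rho_2$. The term $\rho_2$ has no sign. To absorb it, we replace the derivative $\partial_au=v\cdot s_a+e_a\cdot s$ by $D_a=\alpha\,v\cdot s_a+\beta\,e_a\cdot s$. This gives
\[
\mathcal{Q}(\alpha,\beta):=\mathbb{E}\,\kappa_{ab}\ip{D_a}{D_b}=9\alpha^2\rho_1+\alpha\beta(2\rho_1+12\rho_2)+\beta^2(\rho_0+2\rho_1).
\]
If $\kappa\equiv1$, then $(\rho_0,\rho_1,\rho_2)=(42,6,\frac12)$ and $\mathcal{Q}=9(6\alpha^2+2\alpha\beta+6\beta^2)$. In general $\mathcal{Q}$ lies between $\kmin$ and $\kmax$ times this value, because the matrix $\kappa_{ab}(v)$ satisfies the corresponding bounds. Hence
\[
552\,\mathcal{P}(u)=\mathcal{Q}(25,21)-165\,\mathcal{Q}(1,-1)\geq9\,(7446\,\kmin-1650\,\kmax).
\]
This is positive, since $2\cdot7446>9\cdot1650$.
\end{proof}

\begin{thmB}
If $n=7$ and $M$ is $2/9$-pinched, then the frame flow is ergodic.
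\end{thmB}

\begin{proof}
Suppose not. By Theorem \ref{THMknown}, on a finite cover $N$ has a non-zero invariant skew endomorphism $J$, which we may take to be even or odd. The tangent bundle of $S^6$ has no proper non-zero subbundle, so after scaling $J^2=-1$. The orientation of $T_xM$ defined by $v$ and $J(v)$ does not depend on $v$, so $J$ is odd. By Proposition \ref{THMdegree} its degree is at most $3$.

Let $\omega(v)$ be Clifford multiplication by the $2$-form of $J(v)$. Then $v\cdot\omega$ is a sum of three commuting symmetric involutions. Replacing $J$ by $-J$ if necessary, their product is $1$. So $\frac14(1+v\cdot\omega)$ is a projector of rank two which commutes with $v\cdot$. Therefore
\[
\Pi=\tfrac18(1-iv\cdot)(1+v\cdot\omega)=\tfrac18(1+v\cdot\omega-iv\cdot+\,i\omega)
\]
is an invariant Hermitian projector of rank one on $\Sigma\otimes\CC$. It has degree at most $4$, and $\Pi(-v)=\overline{\Pi(v)}$.

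The ring of complex polynomials on $S^6$ is factorial, and its units are constants. So on each sphere the image of $\Pi$ is a free module, and $\Pi=\psi\psi^*$ for a polynomial unit spinor $\psi$. This spinor is unique up to a constant phase. Its degree is half that of $\Pi$, hence at most $2$.

Fix the phase, up to sign, by requiring $\psi(-v)=-\overline{\psi(v)}$. As $v\cdot\psi=i\psi$, we have $\psi=\ell-iv\cdot\ell$ with $\ell=\mathrm{Re}\,\psi$. The function $\ell$ is odd and therefore linear. It lies in a compact set, and $\Pi$ determines $\pm\ell$. So $\pm\ell$ depends continuously on $x$.

Let $d\in\{1,2\}$ be the largest degree of $\psi$, and let $U\subset M$ be the open set where it is attained. On $U$, the polynomials of degree at most $d$ fixed by $\Pi$ form the line $\CC\psi$. Hence $\psi$ is locally smooth there.

Since $\Pi$ is invariant, $X\psi=a\psi$ on $U$, where $a=\psi^*X\psi$ is a purely imaginary polynomial. Comparing degrees gives $\deg a\leq1$. Our choice of phase makes $a$ even, so $\deg a=0$. Thus the part of $\psi$ of degree $d$ satisfies (\ref{EQNnull}) on $U$.

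On the null cone this part is a constant multiple of a polynomial $u=v\cdot s(v)$ as in Lemma \ref{THMpositive}. Indeed, if $d=1$ then $v\cdot\ell$ is constant and we take $s=v\cdot\ell$. If $d=2$ we take $s=\ell+\frac17v\cdot e_a\cdot\ell(e_a)$. Up to sign, $u$ is continuous on $M$, smooth on $U$, and non-zero exactly on $U$.

Let $h=|u(z)|^2$. Let $\chi$ be a smooth convex function which vanishes near $0$ and has $0\leq\chi'\leq1$. Then $\chi(h)$ is smooth on all of $S_2M$, and (\ref{EQNpestov}) gives
\[
0=\int_{S_2M}(X^2+H^2)\chi(h)\geq2\int_{S_2M}\chi'(h)\,\mathcal{R}(u).
\]
Let $\chi'$ tend to $1$ on $(0,\infty)$. Since $\mathcal{R}(u)$ is bounded and vanishes where $h$ does, we obtain $\int_M\mathcal{P}(u)\leq0$. This contradicts Lemma \ref{THMpositive}.
\end{proof}

\appendix
\section{Appendix}

\subsection{The exceptional group in dimension 134}

\begin{lemma}\label{THMe7}
In Theorem \ref{THMknown}, $G$ is not the adjoint group of $E_7$.
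\end{lemma}

\begin{proof}
Suppose it is. The invariant $3$-forms on $N$ are then the multiples of the Lie bracket, which is therefore even or odd. Restrict to one sphere and descend to $\RR P^{133}$, with tautological line bundle $\eta$. Either $N$ or $N\otimes\eta$ becomes a bundle of compact Lie algebras of type $E_7$.

The automorphism group of this algebra is connected, and $N=134-\eta$ is not orientable. So the bundle is $N\otimes\eta=134\eta-1$. Its class $w_2$ is non-zero, because $\binom{134}{2}$ is odd. Hence the obstruction to lifting its structure group to the simply connected group $E_7$ is the non-zero element of $H^2(\RR P^{133};\ZZ/2)$.

This element is the reduction of $c_1(\lambda)$, where $\lambda=\eta\otimes\CC$. The structure group therefore lifts to $(E_7\times\mathrm{U}(1))/\pm1$. The representation of dimension $56$ then gives a bundle $B$ with $B\cong B^*\otimes\lambda$.

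We use the following decompositions of representations of $E_7$:
\begin{align*}
\Lambda^2\mathbf{56}&=\mathbf{1}+\mathbf{1539},\\
\Lambda^4\mathbf{56}&=\mathbf{1}+\mathbf{1539}+\mathbf{365750},\\
\mathbf{133}\otimes\mathbf{133}&=\mathbf{1}+\mathbf{133}+\mathbf{1539}+\mathbf{7371}+\mathbf{8645},\\
\Lambda^3\mathbf{133}&=\mathbf{1}+\mathbf{1539}+\mathbf{7371}+\mathbf{8645}+\mathbf{365750}.
\end{align*}
With $V=134\lambda-1$, they give the relation
\begin{equation}\label{EQNe7}
\Lambda^4B-\lambda\,\Lambda^2B=\Lambda^3V-V^2+V
\end{equation}
in complex $K$-theory, where $\lambda^2=1$.

The reduced $K$-group of $\RR P^{2m+1}$ is cyclic of order $2^m$, generated by $\lambda-1$ \cite{Adams}. Write $B=56+j(\lambda-1)$. From $B=B^*\lambda$ we get $2j\equiv56\bmod2^{66}$. So $B=28+28\lambda$ on $\RR P^{131}$.

Apply to (\ref{EQNe7}) the ring homomorphism $K(\RR P^{131})\to\ZZ/2^{66}$ with $\lambda\mapsto-1$. The generating series of the exterior powers of $B$ and $V$ become $(1-t^2)^{28}$ and $(1-t)^{134}/(1+t)$. The left hand side becomes $378-28=350$. The right hand side becomes $-401130-135^2-135=-419490$. Their difference is $2^{11}\cdot205$, which is not zero modulo $2^{66}$.
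\end{proof}

\subsection{Averages of the curvature terms}\label{SECaverages}

We first integrate $\mathcal{R}(u)$ over a fibre, for $u$ harmonic of degree $d\geq1$. Write $R_{ab}=R(e_a,e_b)$ for a fixed basis. The operator $-iR(e_1,e_2)$ of Lemma \ref{THMpestov} equals $\frac12R(z,\bar z)$, so
\[
\mathcal{R}(u)=\tfrac12\,\mathrm{Re}\,\ip{z_aR_{ab}\cdot u}{z_bu}.
\]
Let $(\cdot,\cdot)$ be the Fischer product on polynomials, for which $\partial_a$ is adjoint to multiplication by $v_a$. By Schur's lemma, the $L^2$ product on the fibre of two homogeneous polynomials of equal degree is a positive multiple of the Fischer product of their harmonic parts.

Let $f,g$ be harmonic of degree $d$. The harmonic part of $v_af$ is $v_af-|v|^2\partial_af/(n+2d-2)$. Its product with $v_bg$ is
\[
\delta_{ab}(f,g)+(\partial_bf,\partial_ag)-\frac{2}{n+2d-2}(\partial_af,\partial_bg).
\]
As $R_{ab}$ is skew in $a,b$, the integral of $\mathcal{R}(u)$ is a positive multiple of $(R_{ab}\cdot u,v_b\partial_au)$. Only $v_b\partial_au-v_a\partial_bu$ contributes, and this is harmonic. On harmonic polynomials the Fischer and Gaussian products agree. So the last expression is $\mathbb{E}\ip{R(e_a,v)\cdot u}{\partial_au}=\mathcal{P}(u)$.

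Now let $u=v\cdot s$ be as in Lemma \ref{THMpositive}. We have $R^\Sigma_{ab}=\frac14R_{abcd}\,e_c\cdot e_d$, and the standard identities
\[
[R^\Sigma(v,e_a),v\cdot]=\kappa_{ab}\,e_b\cdot,\qquad e_a\cdot R^\Sigma(v,e_a)=\tfrac12\Ric(v)\cdot.
\]
They give
\begin{align*}
-\ip{R^\Sigma(v,e_a)u}{\partial_au}={}&-\tfrac12\Ric(v,v)|s|^2-\kappa_{ab}\ip{e_a\cdot s}{v\cdot\partial_bs}\\
&-|v|^2\ip{R^\Sigma(v,e_a)s}{\partial_as}.
\end{align*}
For constant $s$ we have $\kappa_{ab}\ip{\partial_au}{\partial_bu}=\Ric(v,v)|s|^2$, and so $\mathcal{P}(u)=\frac12\rho_0|s|^2$.

For linear $s$, Wick's formula with $n=7$ yields
\begin{gather*}
\mathbb{E}\,|v|^2\kappa_{ab}\ip{s_a}{s_b}=9\rho_1,\qquad\mathbb{E}\,\Ric(v,v)|s|^2=\rho_0+2\rho_1,\\
-\mathbb{E}\,|v|^2\ip{R^\Sigma(v,e_a)s}{s_a}=9\rho_2.
\end{gather*}
It also expresses $\mathbb{E}\,\kappa_{ab}\ip{e_a\cdot s}{v\cdot s_b}$ as
\[
\Ric_{ab}\ip{e_a\cdot s_c}{e_c\cdot s_b}+R_{cadb}\ip{e_a\cdot s_c}{e_d\cdot s_b}+R_{cadb}\ip{e_a\cdot s_d}{e_c\cdot s_b}.
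\]
The first term is $2\rho_1$, because $e_c\cdot s_c=0$. In the second, the terms with $a=d$ give $-\rho_1$, and the others give $2\rho_2$ by the Bianchi identity. The third is $4\rho_2$. The total is $\rho_1+6\rho_2$, and the formula for $\mathcal{Q}(\alpha,\beta)$ follows. Finally,
\[
\mathcal{P}(u)=\mathcal{Q}(1,1)-\tfrac12(\rho_0+2\rho_1)-(\rho_1+6\rho_2)+9\rho_2=\tfrac12(\rho_0+22\rho_1+30\rho_2).
\]

\end{document}
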